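\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\newenvironment{claimproof}{\begin{proof}\renewcommand{\qedsymbol}{$\blacklozenge$}}{\end{proof}}

\newcommand{\K}{\mathbb K}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cI}{\mathcal I}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cle}{\sqsubseteq}
\newcommand{\clt}{\sqsubset}

\title{Nullstellensatz certificates of non-colorability\\ have degree exponential in the girth}
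\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the degree of Nullstellensatz and Polynomial Calculus proofs that a graph of girth $g$ is not $k$-colorable, where $k\geq 3$. We show that the degree is $k^{\Omega(g)}$ for every such graph, with no assumption on its vertex degrees or its chromatic number. This is optimal up to the constant in the exponent, and it improves a bound of Romero and Tun\c{c}el that is linear in $g$. For $k=3$ we obtain $\Omega(2^{g/2}/g)$, which is within a factor $O(g)$ of the Moore bound on the number of vertices.
\end{abstract}

\section{Introduction}

Many combinatorial problems can be written as systems of polynomial equations $f_1=\dots=f_m=0$ over a field $\K$. By Hilbert's Nullstellensatz, such a system has no solution over the algebraic closure of $\K$ exactly when
\[
r_1f_1+\dots+r_mf_m=1
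\]
for some polynomials $r_i$. These form a \emph{Nullstellensatz certificate}, whose \emph{degree} is the largest degree of the $r_i$. Searching for a certificate of a given degree is a problem in linear algebra, so the least degree of a certificate governs the cost of the method. This parameter was studied in proof complexity by Beame et al.\ \cite{BIKPP}. De Loera et al.\ \cite{DLMM} applied the method to the $k$-coloring problem for a graph $G=(V,E)$, using Bayer's system \cite{Bayer}
\begin{equation}\tag{BCOL}\label{BCOL}
\begin{aligned}
p_u&:=x_u^k-1=0, && u\in V,\\
q_{uv}&:=x_u^{k-1}+x_u^{k-2}x_v+\dots+x_v^{k-1}=0, && uv\in E.
\end{aligned}
\end{equation}
Throughout, the characteristic of $\K$ does not divide $k$. The solutions of \eqref{BCOL} are then the proper colorings of $G$ by $k$-th roots of unity.

Lauria and Nordstr\"om \cite{LN} constructed graphs that need certificates of degree linear in the number of vertices. Romero and Tun\c{c}el \cite{RT} asked which combinatorial properties force the degree to be large, and showed that large girth is one of them. They proved that a graph of chromatic number $k+1$ and girth $g>4k$ has no certificate of degree $d$ when $d+k-1<g/(4k)$. Conneryd, de Rezende, Nordstr\"om, Pang and Risse \cite{CRNPR} developed their idea into linear lower bounds for sparse random graphs. The general theorem in \cite{CRNPR} also yields a bound exponential in $g$ when the maximum degree is fixed, but that bound deteriorates as the vertex degrees and the chromatic number grow.

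In the other direction, non-$k$-colorable graphs of girth at least $g$ exist on $k^{O(g)}$ vertices \cite{Erdos}, and they have certificates of degree $k^{O(g)}$. So there is an exponential gap in what is known to follow from the girth alone. We close it. For the rest of the article, let $k\geq3$ and put
\[
t:=\max\{2,\lfloor k/3\rfloor\}.
\]

\begin{theorem}\label{Thm:Main}
Let $G$ be a graph of girth at least $g\geq 3$. For every non-negative integer $d$ with
\[
d+2\leq \frac{t^{\lfloor (g-1)/2\rfloor}}{6g},
\]
the system \eqref{BCOL} has no Nullstellensatz certificate of degree at most $d$ and no Polynomial Calculus refutation of degree at most $d+2$.
\end{theorem}

It follows that the least degree of a certificate, over all graphs of girth at least $g$, is $k^{\Theta(g)}$ (Corollary~\ref{Cor:Tight}), and that the linear systems to be solved are doubly exponential in $g$. The base of the exponential can be compared with the Moore bound. A non-$k$-colorable graph has a subgraph of minimum degree at least $k$, and hence more than $(k-1)^{\lfloor (g-1)/2\rfloor}$ vertices. Theorem~\ref{Thm:Main} has the same base for $k=3$, and loses at most a constant factor in the base for larger $k$.

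The girth is used only to make small subgraphs sparse. The underlying result is the following. The \emph{width} of a refutation is the largest number of distinct variables in one of its monomials, so it never exceeds the degree.

\begin{theorem}\label{Thm:Sparse}
Let $0<\varepsilon<1$ and $\ell>0$. Suppose that every subgraph of $G$ with at most $\ell$ vertices has average degree at most $(1-\varepsilon)(t+1)$. Then \eqref{BCOL} has no Polynomial Calculus refutation of width at most $\varepsilon\ell/2$.
\end{theorem}

For $3$-coloring the random graph $G(n,\lambda/n)$, this gives the degree lower bound $\Omega(n/(\lambda^3\log\lambda))$ (Corollary~\ref{Cor:Random}). The bound in \cite{CRNPR} is $\lambda^{-O(\lambda^5)}n$.

Like \cite{RT,CRNPR}, we follow Razborov \cite{Raz} and Alekhnovich and Razborov \cite{AR} in patching together normal forms modulo the ideals of small subgraphs. In \cite{RT,CRNPR} the normal forms come from a monomial order. A subgraph must then contain all descendants of its vertices in that order, and this causes the dependence on the vertex degrees and the chromatic number. We use no monomial order. Instead, we show that the space of functions on the colorings of a graph is a direct sum of pieces indexed by suitable \emph{closed} vertex sets, and we take the normal forms from this decomposition.

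\section{Notation and Preliminaries}

Graphs are finite and simple. We write $G[X]$ for the subgraph induced by $X$, $e(X)$ for its number of edges, and $e(X,X')$ for the number of edges between disjoint sets $X$ and $X'$. We abbreviate $X\cup\{v\}$ and $X\setminus\{v\}$ to $X+v$ and $X-v$, and $\one(\cdot)$ denotes an indicator. Certificates and refutations remain valid over a larger field, so we assume that $\K$ is algebraically closed.

\subsection{List Coloring and Subgraph Ideals}

Fix a finite set $\Omega$ of colors. A \emph{list graph} $H$ is a graph on a vertex set $W$ together with lists $L(v)\subseteq\Omega$. A \emph{coloring} is always proper and takes its colors from the lists. For $X\subseteq W$, let $R_X$ be the ring of all $\K$-valued functions of $(x_v)_{v\in X}\in\Omega^X$, and let $\cI_X\subseteq R_X$ be the ideal of functions that vanish on all colorings of $H[X]$. If $X\subseteq X'$, then $R_X\subseteq R_{X'}$ and $\cI_X\subseteq\cI_{X'}$. Also $R_\emptyset=\K$ and $\cI_\emptyset=0$.

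Let $\cle$ be a partial order on the subsets of $W$ such that $X\cle U$ implies $X\subseteq U$, and let $\clt$ be its strict version. For every $U\subseteq W$ put
\[
N_U:=\cI_U+\sum_{X\clt U}R_X,
\]
and choose a vector space complement $B_U$ of $N_U$ in $R_U$. By induction on $|U|$,
\begin{equation}\label{Eq:Span}
R_U=\cI_U+\sum_{X\cle U}B_X.
\end{equation}

\begin{definition}
The set $U$ \textbf{splits} if the sum \eqref{Eq:Span} is direct. The list graph $H$ splits if $W$ does.
\end{definition}

Splitting is a condition on dimensions, so it does not depend on the choice of complements. For a graph without edges and the inclusion order, \eqref{Eq:Span} is an algebraic form of the Efron--Stein decomposition \cite{ES}.

If $U$ splits, let $\phi_U$ map $f\in R_U$ to the family of its components in the spaces $B_X$, regarded as an element of the external direct sum $\bigoplus_{X\subseteq W}B_X$. The kernel of $\phi_U$ is $\cI_U$. If $U\cle U'$ and both sets split, then $\phi_{U'}$ extends $\phi_U$.

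\begin{lemma}\label{Lem:Transfer}
Suppose that $W$ splits, and let $S_i\cle W$ and $T_j\cle W$ be two families of sets. If $f\in\sum_iR_{S_i}$ and $f\in\cI_W+\sum_jR_{T_j}$, then
\[
f\in\sum_i\cI_{S_i}+\sum_{i,j}R_{S_i\cap T_j}.
\]
\end{lemma}

\begin{proof}
By \eqref{Eq:Span} for the sets $S_i$, we can write $f=h+\sum_Xf_X$, where $h\in\sum_i\cI_{S_i}$, $f_X\in B_X$, and each $X$ satisfies $X\cle S_i$ for some $i$. The $f_X$ are the components of $\phi_W(f)$. By \eqref{Eq:Span} for the sets $T_j$, such a component is zero unless $X\cle T_j$ for some $j$.
\end{proof}

\section{Polynomial Calculus and Related Work}

A \emph{Polynomial Calculus} (PC) refutation \cite{CEI} of \eqref{BCOL} is a sequence of polynomials ending in $1$. Each member is some $p_u$ or $q_{uv}$, a linear combination of two earlier members, or the product of an earlier member and a variable. Its degree is the largest degree of a member. Expanding a Nullstellensatz certificate of degree $d$ term by term gives a refutation of width at most $d+2$. So it suffices to prove lower bounds on width.

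The usual way to do this \cite{Raz,AR} is to build a linear operator that annihilates every line of a narrow derivation but does not annihilate $1$. For coloring, Romero and Tun\c{c}el order the vertices by the classes of a $(k+1)$-coloring. They reduce each monomial modulo the ideal of a forest, its \emph{essential graph}, which is closed under descendants. Conneryd et al.\ replace the forests by sparse subgraphs. For a graph of maximum degree $\Delta$ and chromatic number $\chi$ whose subgraphs on at most $\ell$ vertices are sufficiently sparse, they obtain the degree bound $\ell/(50\Delta^{\chi-1})$, and they can allow a small exceptional set of vertices of higher degree \cite[Theorem~6.1]{CRNPR}. For random $\Delta$-regular graphs this gives $\Delta^{-O(\Delta)}n$, a bound carried over to cohomological consistency algorithms in \cite{CGP}. For resolution, bounds with polynomial dependence on the density are due to Beame, Culberson, Mitchell and Moore \cite{BCMM}.

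The next lemma is the form of this method that we need. In it, $\Omega$ is a set of $k$-th roots of unity and every vertex of $G$ has the list $\Omega$. A polynomial in the variables of $X$ then defines an element of $R_X$. The elements defined by $p_u$ and $q_{uv}$ lie in $\cI_{\{u\}}$ and $\cI_{\{u,v\}}$.

\begin{lemma}\label{Lem:Patch}
Suppose that every subset of $V$ splits. Let $\cE$ be a family of subsets of $V$ such that
\begin{enumerate}
\item[(a)] $\emptyset\in\cE$, and every set of at most $w$ vertices lies in a member of $\cE$;
\item[(b)] $U\cle U\cup U'$ for all $U,U'\in\cE$.
\end{enumerate}
Then \eqref{BCOL} has no PC refutation of width at most $w$.
\end{lemma}

\begin{proof}
If $f\in R_U\cap R_{U'}$ with $U,U'\in\cE$, then $\phi_U(f)=\phi_{U\cup U'}(f)=\phi_{U'}(f)$ by (b). Denote this common value by $\phi(f)$. By (a), it is defined for every monomial $m$ with at most $w$ variables. For a linear combination $p=\sum_mc_mm$ of such monomials, put $\Phi(p):=\sum_mc_m\phi(m)$. We have $\Phi(1)=\phi_\emptyset(1)\neq0$. We show that $\Phi$ vanishes on every line of a derivation of width at most $w$.

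Let $p$ be a line that is some $p_u$ or $q_{uv}$. One of its monomials contains all its variables, so $p\in\cI_U$ for some $U\in\cE$, and $\Phi(p)=\phi_U(p)=0$. Linear combinations are immediate.

Finally, suppose that $\Phi(p)=0$ and that $x_vp$ is a line. For each monomial $m$ of $p$, choose $U_m\in\cE$ containing the variables of $x_vm$, and write $\phi(m)=(f_{m,X})_X$. Then $f_{m,X}=0$ unless $X\subseteq U_m$, and $x_vm-\sum_Xx_vf_{m,X}\in\cI_{U_m}$. Hence
\[
\Phi(x_vp)=\sum_X\sum_mc_m\,\phi(x_vf_{m,X}),
\]
where $X$ ranges over the sets contained in some $U_m$. For such $X$, the set $X+v$ lies in a member of $\cE$, so $\phi$ is defined and linear on $R_{X+v}$. The inner sum is therefore $\phi(x_v\sum_mc_mf_{m,X})$. This is zero, because $\sum_mc_mf_{m,X}$ is a component of $\Phi(p)$.
\end{proof}

\begin{remark}
The same proof applies to the encoding of \cite{CRNPR}, which has a $0/1$ variable for each vertex and color, if width counts the vertices mentioned in a monomial. Our lower bounds thus hold for that encoding too, over every field.
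\end{remark}

\section{Closed Sets and Splitting}

Our task is now to find an order for which every set splits, and for which small sets of a sparse graph lie in small members of a family $\cE$ as above. The inclusion order does not work.

\begin{example}
Let $H$ be the path $uvw$ with three colors, and let $\cle$ be inclusion. Then $B_\emptyset$ has dimension $1$, each vertex contributes $2$, each edge contributes $6-5=1$, and $\{u,w\}$ contributes $9-5=4$. The total is $13$, but $H$ has only $12$ colorings. So $H$ does not split.
\end{example}

We use one order for three colors, which serves whenever $t=2$, and another when $t\geq3$.

\subsection{Three Colors}\label{Sec:Three}

In this subsection $|\Omega|=3$, and we identify $\Omega$ with $\Z_3$. For a list graph $H$ on $W$, put
\[
\delta(X):=\sum_{v\in X}|L(v)|-2e(X).
\]
Functions of this kind, and the closed sets they define, are familiar from Hrushovski's constructions \cite{Hru}; see also the potential method of Kostochka and Yancey \cite{KY}. We have
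\begin{equation}\label{Eq:Submod}
\delta(X\cup X')+\delta(X\cap X')=\delta(X)+\delta(X')-2e(X\setminus X',X'\setminus X),
\end{equation}
and the same identity holds with any vertex weights in place of the list sizes.

\begin{definition}
Write $U\cle X$ if $U\subseteq X$ and $\delta(U')>\delta(U)$ whenever $U\subsetneq U'\subseteq X$. A set $U$ is \textbf{closed} in $H$ if $U\cle W$.
\end{definition}

\begin{lemma}\label{Lem:Closure}
\begin{enumerate}
\item[(a)] If $S\cle T$ and $X\subseteq T$, then $S\cap X\cle X$.
\item[(b)] The relation $\cle$ is a partial order.
\item[(c)] Every set $X$ has a smallest closed superset, its \emph{closure}. The closure minimizes $\delta$ among the supersets of $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $S\cap X\subsetneq X'\subseteq X$, then \eqref{Eq:Submod} gives $\delta(X')-\delta(S\cap X)\geq\delta(S\cup X')-\delta(S)>0$.

(b) Let $U\cle S\cle T$ and $U\subsetneq X\subseteq T$. By (a), $\delta(X)\geq\delta(S\cap X)\geq\delta(U)$, and equality cannot hold in both places.

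(c) An inclusion-maximal minimizer $X'\supseteq X$ is closed. If $S\supseteq X$ is closed, then $S\cap X'\cle X'$, so the minimality of $\delta(X')$ forces $X'\subseteq S$.
\end{proof}

The core of the article is the following statement. It has no sparsity hypothesis.

\begin{proposition}\label{Prop:Three}
Every list graph with colors from $\Z_3$ splits.
\end{proposition}

The proof is by induction on the \emph{size} $|W|+e(W)+\sum_v|L(v)|$, and it needs two lemmas. The first removes a leaf. Coloring a vertex as a function of a neighbor is a step in \cite{CRNPR} as well. The point here is that the neighbor need not be added to the sets involved.

\begin{lemma}\label{Lem:Leaf}
Suppose that every list graph smaller than $H$ splits. Let $b$ be a vertex of degree at most one with $|L(b)|=2$, and let $S_1,\dots,S_m$ be closed in $H$. If $f\in R_{W-b}$ lies in $\cI_W+\sum_iR_{S_i}$, then $f\in\cI_{W-b}+\sum_iR_{S_i-b}$.
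\end{lemma}

\begin{proof}
Let $L(b)=\{\alpha,\beta\}$ and $f-\sum_if_i\in\cI_W$ with $f_i\in R_{S_i}$. If $b$ is isolated, substitute $x_b=\alpha$. Otherwise let $u$ be its neighbor, and put $\partial f_i:=f_i|_{x_b=\beta}-f_i|_{x_b=\alpha}$. Every coloring of $H-b$ extends to $H$ by giving $b$ the color $\beta$ if $x_u=\alpha$, and the color $\alpha$ otherwise. Thus
\[
f\equiv\sum_if_i|_{x_b=\alpha}+\one(x_u=\alpha)\sum_i\partial f_i \pmod{\cI_{W-b}}.
\]
Let $J:=\{i:b\in S_i,\ u\notin S_i\}$ and $J':=\{i:b,u\in S_i\}$. Every term on the right lies in some $R_{S_i-b}$, except for $\one(x_u=\alpha)h$, where $h:=\sum_{i\in J}\partial f_i$. So assume that $J\neq\emptyset$. Since $\delta(S_i+u)>\delta(S_i)$ for $i\in J$, we have $|L(u)|=3$.

Obtain $H^*$ from $H-b$ by deleting $\alpha$ and $\beta$ from $L(u)$, and mark its data with a star. Every coloring of $H^*$ extends to $b$ in both ways, and $f$ does not depend on $x_b$. Hence $h+\sum_{i\in J'}\partial f_i\in\cI^*_{W-b}$. Moreover $\delta^*(X)=\delta(X+b)-2$ for all $X\subseteq W-b$, so $S_i-b$ is closed in $H^*$ for $i\in J\cup J'$. As $H^*$ splits, Lemma~\ref{Lem:Transfer} gives
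\[
h\in\sum_{i\in J}\cI^*_{S_i-b}+\sum_{i\in J'}R_{S_i-b}.
\]
For $i\in J$ we have $u\notin S_i$, so $\cI^*_{S_i-b}=\cI_{S_i-b}\subseteq\cI_{W-b}$. For $i\in J'$ we have $u\in S_i$. Therefore $\one(x_u=\alpha)h\in\cI_{W-b}+\sum_{i\in J'}R_{S_i-b}$.
\end{proof}

The second lemma is combinatorial. Let $F$ be a graph with vertex weights $\omega(v)\in\{1,2,3\}$, and put $s(X):=\sum_{v\in X}\omega(v)-2e_F(X)$. Call $F$ \emph{positive} if $s(X)\geq1$ for all nonempty $X$, and call $X$ \emph{tight} if $s(X)=1$. For adjacent vertices $v$ and $a$, a \emph{witness for $(v,a)$} is a set $X$ with $a\in X$, $v\notin X$ and $s(X)\leq2$.

\begin{lemma}\label{Lem:Color}
Let $F$ be positive and let $Z$ be its set of vertices of weight one. Suppose that $(z,a)$ has a witness for every edge $za$ with $z\in Z$. Then there is a map $c:V(F)\to\Z_3$ under which an edge is monochromatic if and only if it has an end in $Z$.
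\end{lemma}

\begin{proof}
Call $X$ \emph{good} if $F[X]$ has such a map. Adding a constant to the map preserves this property. By \eqref{Eq:Submod} and positivity, if a tight set $M$ meets $X$, then $s(X\cup M)\leq s(X)$, and if $X$ is also tight, then so is $X\cap M$.

Choose a partition of $V(F)$ with as few parts as possible in which each part is a single vertex or is tight and good. Every part $M$ is good and has $s(M)\leq3$, and every part that meets $Z$ is tight. An edge is \emph{pending at $M$} if it joins a vertex of $Z\cap M$ to a vertex outside $M$.

We first show that a union $T$ of parts is good if it has the following property:
\begin{quote}
$(*)$ Whenever an edge of $F[T]$ is pending at $M$, it is the only edge of $F[T]$ leaving $M$.
\end{quote}
The property survives the removal of a part, so we use induction on the number of parts. If an edge of $F[T]$ is pending at $M$, take maps for $T\setminus M$ and $M$, and shift the second to make this edge monochromatic. Otherwise no edge between parts of $T$ has an end in $Z$. Since
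\[
1\leq s(T)=\sum_{M\subseteq T}\bigl(s(M)-e_F(M,T\setminus M)\bigr),
\]
some part $M$ sends at most two edges to $T\setminus M$. One of the three shifts of its map makes none of these edges monochromatic. So $T$ is good.

It remains to show that no edge is pending, for then $V(F)$ satisfies $(*)$. Suppose that $za$ is pending at $M$, with $z\in Z\cap M$, and let $X$ be a witness for $(z,a)$. If $X$ met $M$, then \eqref{Eq:Submod} would give $s(X\cup M)\leq2+1-1-2=0$. So $X$ is disjoint from $M$. Adding to $X$ all the parts that it meets keeps it disjoint from $M$ and keeps $s(X)\leq 2$. Now $1\leq s(X\cup M)\leq3-2e_F(X,M)$. Thus $T_{za}:=X\cup M$ is a tight union of at least two parts, in which $za$ is the only edge leaving $M$.

Let $T$ be inclusion-minimal among the tight unions of at least two parts. For every pending edge $z'a'$ of $F[T]$, the set $T\cap T_{z'a'}$ is another such union, so $T\subseteq T_{z'a'}$. Hence $T$ satisfies $(*)$ and is good. Merging its parts contradicts the choice of the partition.
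\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Three}]
Let $H$ be a counterexample of least size. There are $f_X\in B_X$, indexed by the closed sets and not all zero, whose sum lies in $\cI_W$. Among the sets with $f_X\neq0$, choose $U$ with $\delta(U)$ largest, and let $\cS$ consist of the others. Put $f:=f_U$. Then
\begin{equation}\label{Eq:Relation}
f\in R_U\setminus N_U,\qquad f\in\cI_W+\sum_{S\in\cS}R_S.
\end{equation}
Each $S\in\cS$ is closed and has $\delta(S)\leq\delta(U)$. It does not contain $U$, because $U$ is closed. If $S\subseteq U$, then $S\clt U$ and $\delta(S)<\delta(U)$. In particular, \eqref{Eq:Relation} shows that $Y:=W\setminus U$ is nonempty.

We will reach a contradiction by simplifying $H$ outside $U$. A \emph{restriction} is a list graph $H'$, smaller than $H$, on a set $W'$ with $U\subseteq W'\subseteq W$, such that $H'[U]=H[U]$ and one fixed assignment of colors to $W\setminus W'$ extends every coloring of $H'$ to a coloring of $H$. We write $\delta'$ and $\cI'$ for the data of $H'$. We write $U'$ and $S'$ for the closures in $H'$ of $U$ and of $S\cap W'$.

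\begin{claim}\label{Cl:Restrict}
No restriction has both of the following properties.
\begin{enumerate}
\item[(R1)] $H'[U']$ is obtained from $H[U]$ by successively attaching zero or more leaves with lists of size two.
\item[(R2)] No $S'$ with $S\in\cS$ contains $U$.
\end{enumerate}
Moreover, (R2) follows from
\begin{enumerate}
\item[(R3)] $\delta'(U')=\delta(U)$, and $\delta'(S\cap W')\leq\delta(U)$ for all $S\in\cS$, with strict inequality if $S\cap W'\subseteq U'$.
\end{enumerate}
\end{claim}

\begin{claimproof}
Substituting the fixed colors in \eqref{Eq:Relation} gives $f\in\cI'_{W'}+\sum_SR_{S'}$. Since $H'$ splits, Lemma~\ref{Lem:Transfer} gives $f\in\cI'_{U'}+\sum_SR_{S'\cap U'}$. By (R1), we can remove the vertices of $U'\setminus U$ one at a time using Lemma~\ref{Lem:Leaf}; the sets involved remain closed by Lemma~\ref{Lem:Closure}(a). We obtain $f\in\cI_U+\sum_SR_{S'\cap U}$. By (R2), each $S'\cap U\clt U$. So $f\in N_U$, a contradiction.

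Now assume (R3) and $U\subseteq S'$. Then $U'\subseteq S'$ and $\delta'(S')\leq\delta'(S\cap W')\leq\delta'(U')$. As $U'$ is closed, $S'=U'$ and both inequalities are equalities. This contradicts (R3).
\end{claimproof}

Since $U$ is closed, $|L(v)|>2e(\{v\},U)$ for all $v\in Y$. So the lists in $Y$ are nonempty, and a vertex of $Y$ that has a neighbor in $U$ has just one such neighbor and has a list of size three.

\begin{claim}\label{Cl:Lists}
Every vertex of $Y$ has at least two colors in its list. Those with exactly two have degree at least two.
\end{claim}

\begin{claimproof}
Suppose that $v\in Y$ has one color. Deleting $v$, and deleting its color from the lists of its neighbors, gives a restriction $H'$. We show that $S-v$ is closed in $H'$ whenever $S$ is closed in $H$. Let $X\subseteq W\setminus(S+v)$ be nonempty and contain $j$ neighbors of $v$, and put $\mu:=\delta((S-v)\cup X)-\delta(S-v)$. If $v\in S$, then $\mu=\delta(S\cup X)-\delta(S)+2j\geq2j+1$. If $v\notin S$, then $\mu\geq1$ and
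\[
1\leq\delta((S\cup X)+v)-\delta(S)\leq\mu+1-2j.
\]
In both cases $\mu\geq\max\{1,2j\}>j$. The corresponding difference for $\delta'$ is at least $\mu-j>0$, as required. Hence $U'=U$ and $S'=S-v$, which contradicts Claim~\ref{Cl:Restrict}.

If $b\in Y$ has two colors and degree at most one, then Lemma~\ref{Lem:Leaf} gives $f\in\cI_{W-b}+\sum_SR_{S-b}$. The sets $U$ and $S-b$ are closed in $H-b$, which splits. Lemma~\ref{Lem:Transfer} gives $f\in\cI_U+\sum_SR_{S\cap U}\subseteq N_U$, a contradiction.
\end{claimproof}

Next we grow trees out of $U$. An \emph{attachment} is a set $Z\subseteq Y$ of vertices with lists of size three, together with a neighbor $\pi(z)\in U\cup Z$ of each $z\in Z$, subject to two conditions: iterating $\pi$ always leads to $U$, and every edge between $Y$ and $U$ has the form $z\pi(z)$. Let $F$ be $H[Y]$ without the edges $z\pi(z)$. Give it the weights $\omega(z)=1$ for $z\in Z$ and $\omega(v)=|L(v)|$ otherwise. For $X\subseteq Y$ we have
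\begin{equation}\label{Eq:Excess}
\delta(U\cup X)-\delta(U)=s(X)+2\,|\{z\in X\cap Z:\pi(z)\notin U\cup X\}|.
\end{equation}
The neighbors of $U$ in $Y$ form an attachment, and its graph $F$ is positive because $U$ is closed. Fix an attachment with $F$ positive and $|Z|$ as large as possible.

By Claim~\ref{Cl:Lists}, $Z$ is exactly the set of vertices of weight one. It is independent in $F$ by positivity. All edges of $H$ at a vertex of $Y\setminus Z$ belong to $F$.

\begin{claim}\label{Cl:Witness}
\begin{enumerate}
\item[(a)] If $va$ is an edge of $F$ and $\omega(v)\leq2$, then $(v,a)$ has a witness.
\item[(b)] If $b$ has weight two and degree two, then $(b,a)$ has a tight witness for some neighbor $a$.
\end{enumerate}
\end{claim}

\begin{claimproof}
(a) Suppose not. Then $\omega(a)=3$, and
\begin{equation}\label{Eq:NoWitness}
s(X)-2\cdot\one(a\in X,\ v\notin X)\geq1\qquad\text{for all nonempty }X\subseteq Y.
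\end{equation}
If $v\in Z$, add $a$ to $Z$ with $\pi(a):=v$. The new function $s$ is the left side of \eqref{Eq:NoWitness}, which contradicts the choice of $Z$. If $\omega(v)=2$, delete the edge $va$ and replace $L(a)$ by $\Omega\setminus L(v)$. This is a restriction with $\delta'(X)=\delta(X)-2\cdot\one(a\in X,\ v\notin X)$. By \eqref{Eq:Excess} and \eqref{Eq:NoWitness}, $U'=U$. So (R1) and (R3) hold, a contradiction.

(b) Suppose not. Let $j(X)$ be the number of neighbors of $b$ in $X$. Every nonempty $X\subseteq Y-b$ has $s(X)\geq j(X)+1$. Indeed, for $j(X)=1$ this is our assumption, and for $j(X)=2$ it follows from $s(X+b)\geq1$. Fix a color $\beta\in L(b)$, delete $b$, and remove exactly one color from the list of each neighbor, choosing $\beta$ if it is present. This is a restriction with
\[
\delta'(X)=\delta(X)-j(X)=\delta(X+b)-(2-j(X))\qquad\text{for }X\subseteq W-b.
\]
By \eqref{Eq:Excess}, $U'=U$. Since $j(X)\leq2$ always, and $j(X)=0$ for $X\subseteq U$, (R3) holds. This is again a contradiction.
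\end{claimproof}

For each edge $ba$ with $\omega(b)=2$, let $D_{ba}$ be a witness for $(b,a)$ with the least value of $s$, and inclusion-maximal subject to that.

\begin{claim}\label{Cl:Branch}
The set $D=D_{ba}$ has the following properties.
\begin{enumerate}
\item[(D1)] The only neighbor of $b$ in $D$ is $a$.
\item[(D2)] If $a\in X\subseteq Y-b$, then $s(X)\geq s(D)$, with strict inequality if $X\supsetneq D$.
\item[(D3)] Apart from $ab$, no edge of $F$ joins a vertex of $D$ of weight at most two to a vertex outside $D$.
\end{enumerate}
If $b$ and $a$ are chosen so that $|D_{ba}|$ is least, then $D$ has no vertex of weight two.
\end{claim}

\begin{claimproof}
(D1) follows from $s(D+b)\geq1$, and (D2) from the choice of $D$. For (D3), let $va'$ be such an edge, with $v\in D$, and let $X$ be a witness for $(v,a')$. By \eqref{Eq:Submod},
\[
s(D\cup X)\leq s(D)+2-s(D\cap X)-2e_F(D\setminus X,X\setminus D),
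\]
and the last term counts the edge $va'$. If $b\notin X$, we get $s(D\cup X)\leq s(D)$, contrary to (D2). If $b\in X$ and $a\in X$, then $s(D\cap X)\geq s(D)$ by (D2). If $b\in X$ and $a\notin X$, then the last term also counts $ab$. In these two cases $s(D\cup X)\leq0$, which is impossible.

Now let $|D|$ be least, and suppose that $b'\in D$ has weight two. Let $a_1,\dots,a_j$ be its neighbors, so that $j\geq2$, and put $D_i:=D_{b'a_i}$. Suppose that $b\notin D_i$ for some $i$. Then $a_i\neq b$, so $a_i\in D$ by (D3). Thus $s(D\cap D_i)\geq s(D_i)$ by (D2) for $D_i$, and $s(D\cup D_i)\leq s(D)$ by \eqref{Eq:Submod}. Now (D2) gives $D_i\subseteq D-b'$, contrary to the choice of $D$.

So all the $D_i$ contain $b$. Applying \eqref{Eq:Submod} $j-1$ times and then adding $b'$, we get
\[
1\leq s\bigl((D_1\cup\dots\cup D_j)+b'\bigr)\leq\sum_is(D_i)-(j-1)+2-2j.
\]
Since each $s(D_i)\leq2$, this forces $j=2$ and $s(D_1)=s(D_2)=2$, contrary to Claim~\ref{Cl:Witness}(b).
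\end{claimproof}

We now build one last restriction. If $F$ has a vertex of weight two, let $D=D_{ba}$ have least cardinality. Otherwise let $D:=Y$, and ignore every mention of $a$ and $b$ below. Put $P:=D\setminus Z$. All vertices of $D$ have the full list $\Omega$. Let $Q$ be the set of vertices of $Y\setminus(D+b)$ that have an $F$-neighbor in $D$. For $v\in Q$, (D2) gives $\omega(v)>2e_F(\{v\},D)$. So $v$ has weight three and exactly one neighbor in $D$, and this neighbor lies in $P$ by (D3).

By Claim~\ref{Cl:Witness}(a), Lemma~\ref{Lem:Color} gives a map $c:Y\to\Z_3$, to which we may add any constant. Choose $L'(b)\subseteq L(b)$ of size $s(D)$, and choose the constant as follows. If $a\in P$, arrange that $c(a)\notin L'(b)$. If $a\in Z$, then $s(D)=1$ by (D2), and we arrange that $L'(b)=\{c(a)\}$. Obtain $H'$ from $H$ by these steps:
\begin{enumerate}
\item Delete the edge $ab$, and give $b$ the list $L'(b)$.
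\item Give each $z\in Z\cap D$ the list $\Omega\setminus\{c(z)\}$.
\item Give each $v\in Q$ a list of one color, different from the value of $c$ at its neighbor in $P$.
\item Delete $P$.
\end{enumerate}
The map $c$ is proper on $P$, and every neighbor in $P$ of a vertex $z\in Z\cap D$ has the value $c(z)$. No edge joins $P$ to $U$, and the edges from $D$ to $Q+b$ were provided for above. So $c|_P$ extends every coloring of $H'$ to a coloring of $H$, and $H'$ is a restriction.

The deleted edges are exactly the edges of $F$ that meet $D$. Hence, for $X\subseteq W$,
\begin{equation}\label{Eq:Drop}
\begin{split}
\delta(X)-\delta'(X\setminus P)={}&s(X\cap D)+2|X\cap Q|+(2-s(D))\one(b\in X)\\
&-2e_F\bigl(X\cap D,(X\cap Y)\setminus D\bigr).
\end{split}
\end{equation}
If $a,b\in X$, the right side is at least $s(X\cap D)-s(D)\geq0$. Otherwise it is at least $s(X\cap D)$. Thus $\delta'(X\setminus P)\leq\delta(X)$, and the inequality is strict if $X$ meets $D$ and avoids $b$.

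Next let $X\subseteq Y\setminus P$ and $X_0:=X\setminus D$. Subtracting \eqref{Eq:Drop}, applied to $U\cup X$, from \eqref{Eq:Excess} gives
\[
\delta'(U\cup X)-\delta(U)=\sigma(X_0)+2\,|\{z\in X\cap Z:\pi(z)\notin U\cup X\}|,
\]
where
\[
\sigma(X_0):=s(X_0)-2|X_0\cap Q|-(2-s(D))\one(b\in X_0)=
\begin{cases}
s(X_0\cup D)&\text{if }b\in X_0,\\
s(X_0\cup D)-s(D)&\text{otherwise.}
\end{cases}
\]
By positivity and (D2), $\sigma(X_0)>0$ unless $X_0=\emptyset$. By Lemma~\ref{Lem:Closure}(c), it follows that $\delta'(U')=\delta(U)$, that $U'\setminus U\subseteq Z\cap D$, and that $\pi$ maps $U'\setminus U$ into $U'$. The only edges of $H'[U']$ outside $H[U]$ are the edges $z\pi(z)$, so (R1) holds.

Finally, let $S\in\cS$. We have $\delta'(S\setminus P)\leq\delta(S)\leq\delta(U)$. If $S\setminus P\subseteq U'$, then $S\subseteq U\cup D$. Either $S$ meets $D$, and the first inequality is strict, or $S\subseteq U$, and the second is strict. So (R3) holds. This contradicts Claim~\ref{Cl:Restrict} and proves the proposition.
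\end{proof}

\subsection{Many Colors}\label{Sec:Many}

In this subsection $|\Omega|\geq3t$, and every vertex of $G$ has the list $\Omega$. We now write $U\cle X$ if $U$ can be obtained from $X$ by repeatedly deleting a vertex of degree at most $t$ in the current induced subgraph. This is a partial order.

For a list graph $H$, let $K(H)$ be the simplicial complex whose faces are the colorings of induced subgraphs of $H$, viewed as sets of pairs (vertex, color). It always contains the empty face. We use reduced homology with coefficients in $\K$. The next lemma adapts the nerve argument of Bj\"orner, Lov\'asz, Vre\'cica and \v{Z}ivaljevi\'c \cite{BLVZ} for chessboard complexes. The complexes $K(H)$ are also studied, under local conditions on the list sizes, in \cite{BB}.

\begin{lemma}\label{Lem:Homology}
Let $H$ be a list graph of maximum degree at most $t$, and put
\[
\Psi(H):=\sum_v\min\Bigl\{1,\ \frac{\max\{0,\,|L(v)|-2\deg v\}}{t}\Bigr\}.
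\]
Then $\widetilde H_j(K(H))=0$ whenever $j+1<\Psi(H)$.
\end{lemma}

\begin{proof}
We use induction on the number of vertices. If $\Psi(H)=0$, there is nothing to prove. Otherwise choose $v$ with $|L(v)|>2\deg v$. Every face that leaves $v$ uncolored extends to $v$. So $K(H)$ is the union of the stars $K_\alpha$ of the vertices $(v,\alpha)$, $\alpha\in L(v)$. By repeated use of the Mayer--Vietoris sequence, it suffices to show that
\[
\widetilde H_{j-|A|+1}\Bigl(\bigcap_{\alpha\in A}K_\alpha\Bigr)=0\qquad\text{for all nonempty }A\subseteq L(v).
\]
If $|A|=1$, the complex is a cone. If $|A|\geq2$, it is $K(H_A)$, where $H_A$ is obtained by deleting $v$ and removing $A$ from the lists of its neighbors. At each of the at most $t$ neighbors $u$, the quantity $|L(u)|-2\deg u$ drops by at most $|A|-2$. Hence $\Psi(H_A)\geq\Psi(H)-1-(|A|-2)>(j-|A|+1)+1$, and the induction hypothesis applies.
\end{proof}

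\begin{proposition}\label{Prop:Many}
Every set $W\subseteq V$ splits.
\end{proposition}

\begin{proof}
We use induction on $|W|$. Suppose that $\sum_{X\cle W}f_X\in\cI_W$ with $f_X\in B_X$. Then $f_W\in B_W\cap N_W=0$. Let $Y=\{y_1,\dots,y_m\}$ be the set of vertices of degree at most $t$ in $G[W]$. If $m=0$, we are done. Assign each $X\clt W$ to one index $i$ with $X\cle W-y_i$, and let $h_i\in R_{W-y_i}$ be the sum of the $f_X$ assigned to $i$. Thus $\sum_ih_i\in\cI_W$.

Fix a coloring of $G[W\setminus Y]$. Let $H$ be $G[Y]$, where the list of $y$ consists of the colors not used on its neighbors in $W\setminus Y$. Then
\[
|L(y)|\geq3t-(t-\deg_Hy)\geq t+2\deg_Hy,
\]
so $\Psi(H)=m$. By Lemma~\ref{Lem:Homology}, the reduced homology of $K(H)$ vanishes in dimension $m-2$. Since $\K$ is a field, so does the reduced cohomology.

The faces of dimension $m-2$ are the colorings of the graphs $H-y_i$. Orient all faces by the order of $Y$. The cochain that equals $(-1)^ih_i$ on the colorings of $H-y_i$ is a cocycle, and hence a coboundary. Written out, this gives functions $h_{ij}=-h_{ji}$ on the colorings of $H-y_i-y_j$ such that $h_i=\sum_{j\neq i}h_{ij}$ on the colorings of $H-y_i$.

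Do this for every coloring of $G[W\setminus Y]$, and extend by zero elsewhere. We obtain $h_{ij}=-h_{ji}\in R_{W-y_i-y_j}$ with $h_i-\sum_{j\neq i}h_{ij}\in\cI_{W-y_i}$. All proper subsets of $W$ split, and $W-y_i-y_j\cle W-y_i$. Therefore
\[
(f_X)_X=\sum_i\phi_{W-y_i}(h_i)=\sum_i\sum_{j\neq i}\phi_{W-y_i-y_j}(h_{ij})=0.\qedhere
\]
\end{proof}

\section{Main Theorem}

If $t=2$, let $\Omega$ consist of any three $k$-th roots of unity, and use the order of Section~\ref{Sec:Three}. If $t\geq3$, let $\Omega$ consist of all $k$-th roots of unity, and use the order of Section~\ref{Sec:Many}. Give every vertex of $G$ the list $\Omega$. By Propositions~\ref{Prop:Three} and~\ref{Prop:Many}, every subset of $V$ splits. It remains to find the family $\cE$, which takes the place of the essential graphs of \cite{RT}.

\begin{proof}[Proof of Theorem~\ref{Thm:Sparse}]
Put $\delta(X):=(t+1)|X|-2e(X)$. For $t=2$ this is the function of Section~\ref{Sec:Three}. By hypothesis, $\delta(X)\geq\varepsilon(t+1)|X|$ whenever $|X|\leq\ell$. Let $\cE$ consist of the sets $U$ with $|U|\leq\ell/2$ such that $\delta(X)>\delta(U)$ for all $X\supsetneq U$ with $|X|\leq\ell$. We check the hypotheses of Lemma~\ref{Lem:Patch} with $w=\varepsilon\ell/2$.

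Clearly $\emptyset\in\cE$. Let $|S|\leq w$. Among the supersets of $S$ with at most $\ell$ vertices, choose $U$ that minimizes $\delta$ and is inclusion-maximal subject to that. Then
\[
\varepsilon(t+1)|U|\leq\delta(U)\leq\delta(S)\leq(t+1)w,
\]
so $|U|\leq\ell/2$ and $U\in\cE$. This proves (a).

Let $U,U'\in\cE$ and $U\subsetneq X\subseteq U\cup U'$. Then $|X|\leq\ell$, so $\delta(X)>\delta(U)$. For $t=2$ this is (b). For $t\geq3$ it gives
\[
\sum_{v\in X\setminus U}\deg_{G[X]}v\leq2\bigl(e(X)-e(U)\bigr)<(t+1)|X\setminus U|.
\]
So some vertex of $X\setminus U$ has degree at most $t$ in $G[X]$. Deleting such vertices one at a time reduces $U\cup U'$ to $U$, which proves (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
Let $j:=\lfloor(g-1)/2\rfloor\geq1$. Alon, Hoory and Linial \cite{AHL} proved that a graph of girth at least $2j+1$ and average degree $\rho\geq2$ has at least $1+\rho\sum_{i=0}^{j-1}(\rho-1)^i$ vertices. In particular, it has more than $(\rho-1)^j$.

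Put $\varepsilon:=1/(3j)$. If a subgraph of $G$ has average degree $\rho>(1-\varepsilon)(t+1)$, then
\[
\rho-1>t-\frac{t+1}{3j}\geq t\Bigl(1-\frac1{2j}\Bigr)\geq1.
\]
By Bernoulli's inequality, this subgraph has more than $t^j/2$ vertices. So Theorem~\ref{Thm:Sparse} applies with $\ell=t^j/2$, and every PC refutation has width greater than $t^j/(12j)\geq t^j/(6g)\geq d+2$. A certificate of degree at most $d$, or a refutation of degree at most $d+2$, would give a refutation of width at most $d+2$.
\end{proof}

Let $D(k,g)$ be the least degree of a Nullstellensatz certificate for \eqref{BCOL}, over all non-$k$-colorable graphs of girth at least $g$.

\begin{corollary}\label{Cor:Tight}
There are absolute constants $c,C,g_0>0$ such that $k^{cg}\leq D(k,g)\leq k^{Cg}$ for all $k\geq3$ and $g\geq g_0$.
\end{corollary}

\begin{proof}
The lower bound follows from Theorem~\ref{Thm:Main}, since $t\geq\max\{2,k^{1/3}\}$. For the upper bound, there is a non-$k$-colorable graph of girth at least $g$ with $n\leq9g(k+1)^{6g+1}$ vertices. This is the quantitative form of the theorem of Erd\H{o}s \cite{Erdos} that is quoted in \cite[Section~1]{RT}. Take any certificate for this graph and reduce the multipliers $r_{uv}$ of the $q_{uv}$ modulo the $p_u$, so that they have degree at most $(k-1)n$. Division by the $p_u$ then writes $1-\sum r_{uv}q_{uv}$ as $\sum r_up_u$ with $\deg r_u\leq(k-1)n$.
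\end{proof}

\begin{corollary}\label{Cor:Random}
Let $\gamma:=(t+1)/(t-1)$, and let $\lambda=\lambda(n)\geq3$ satisfy $\lambda^\gamma=o(n)$. With probability tending to one, every PC refutation of \eqref{BCOL} for $G(n,\lambda/n)$ has width $\Omega(n/(\lambda^\gamma\log\lambda))$.
\end{corollary}

\begin{proof}
Put $\varepsilon:=1/(6\ln\lambda)$, $\rho:=(1-\varepsilon)(t+1)\geq5/2$ and $\ell:=\mathrm e^{-15}n/\lambda^\gamma$. We have $\rho/(\rho-2)\leq\gamma+12\varepsilon$, so $\lambda^{\rho/(\rho-2)}\leq\mathrm e^2\lambda^\gamma$. For $1\leq i\leq\ell$, the probability that some $i$ vertices span at least $\rho i/2$ edges is at most
\[
\Bigl(\frac{\mathrm en}{i}\Bigr)^i\Bigl(\frac{\mathrm ei\lambda}{n}\Bigr)^{\rho i/2}
\leq\Bigl[\mathrm e^{1+\rho/2}\Bigl(\frac{i}{\mathrm e^{13}\ell}\Bigr)^{\rho/2-1}\Bigr]^i
\leq\mathrm e^{-i}\Bigl(\frac i\ell\Bigr)^{1/4}.
\]
The sum over $i$ is $O(\ell^{-1/4})=o(1)$. Now apply Theorem~\ref{Thm:Sparse}.
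\end{proof}

\section{Concluding Remarks}

We have shown that girth alone forces Nullstellensatz certificates and PC refutations to have degree $k^{\Omega(g)}$, and that this order of growth is correct. The restriction $k\geq3$ is necessary, since for $k=2$ every odd cycle has a certificate of degree one.

Two questions about the constants remain. We reach the base $k-1$ of the Moore bound only for $k=3$. For larger $k$, it would follow from a positive answer to the next problem, by running the proofs of Theorems~\ref{Thm:Sparse} and~\ref{Thm:Main} with $t=k-1$ and the order of Section~\ref{Sec:Three}.

\begin{problem}
Does Proposition~\ref{Prop:Three} hold for any number of colors, with the same function $\delta(X)=\sum_{v\in X}|L(v)|-2e(X)$?
\end{problem}

Our upper bound on $D(k,g)$ uses only the number of vertices of the graph. The exponential growth rate of the least possible number of vertices is itself unknown, but one can still ask how the two quantities compare.

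\begin{problem}
For fixed $k$, is $\log D(k,g)$ asymptotic, as $g\to\infty$, to the logarithm of the least number of vertices of a non-$k$-colorable graph of girth at least $g$?
\end{problem}

\end{document}
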